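\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\uu}{\mathbf u}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Renormalization and mean curvature flow]{Renormalization and mean curvature flow for long-range sigma models}
\author{Claude}
\date{Autonomous unpublished manuscript}

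\begin{abstract}
We consider spins on $\Z$ or $\Z^2$ with values in a submanifold of $\R^N$, interacting through a fractional energy. This class includes a lattice version of the boundary sigma model, for which perturbation theory predicts that renormalization moves the target by mean curvature. We prove the prediction for every target which is an orbit of a compact linear group. In the joint limit of low temperature and large scales, block spins concentrate on the mean curvature flow of the target, at a time equal to the variance of the corresponding free field. This holds for all times, the flow being continued through its singularities, and it determines the limit of the spontaneous magnetization. For convex targets without symmetry we prove a one-sided bound. No expansion is used: the fluctuations are bounded from above by Gaussian domination and from below by convex duality.
\end{abstract}

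\maketitle

\section{Introduction}

The infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}, extended to long-range couplings in \cite{FILS}, shows that the spontaneous magnetization $m_*$ of the $O(N)$ model at inverse temperature $\beta$ satisfies
\begin{equation}\label{intro.IR}
m_*^2\ge1-N\,T,\qquad T=\int\frac{dk}{\beta E(k)},
\end{equation}
where $E$ is the symbol of the interaction. In words, each component fluctuates no more than a free field, whose variance is $T$. The renormalization group gives a finer, but nonrigorous, description: the fluctuations at short scales deform the space in which the spins live, according to a geometric flow. For the two-dimensional sigma model this is the Ricci flow \cite{Friedan}. For a free field in a half-plane with boundary values constrained to a submanifold, it is the mean curvature flow of that submanifold \cite{Leigh,BS}. Both equations come from a one-loop computation. Here we address the problem of deriving the second one from the Gibbs measure.

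Let $d\in\{1,2\}$. We consider spins $S_x$, $x\in\Z^d$, in a compact set $\M\subset\R^N$, with energy
\begin{equation}\label{intro.E}
\E(S)=\frac12\sum_{\{x,y\}}\frac{|S_x-S_y|^2}{|x-y|^{d+2s}},\qquad \frac d4\le s\le\frac d2 .
\end{equation}
For $d=1$ and $s=\frac12$ this is a discrete form of the Dirichlet energy of the harmonic extension to the half-plane, so we recover the boundary model above. For $d=2$ and $s=1$ it is the borderline interaction for the Mermin--Wagner theorem. The \emph{block spin} $M_r$ is the mean of the spins in a cube of side $r$. The \emph{clock} $T(r)$ is the variance which one component of the free field with energy \eqref{intro.E} accumulates between the scales $1$ and $r$.

\medskip
\noindent\textbf{The joint limit.} Suppose that $\M$ is an orbit of a compact group $G\subset O(N)$. Spheres, Grassmannians, flag manifolds and compact Lie groups are examples, in any of their equivariant embeddings. Let $\beta\to\infty$, and let $r$ and $s$ vary in any way such that
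$$
T(r)\to\tau\in[0,\infty).
$$
Theorem \ref{teo.main} states that, in the states with periodic boundary conditions,
$$
\av{\dist(M_r,\M_\tau)^2}\to0,\qquad\text{where }\M_0=\M\text{ and }\M_t\text{ moves with velocity }\tfrac12\vec H .
$$
Here $\vec H$ is the mean curvature vector. When the flow becomes singular, $\M_t$ collapses onto an orbit of lower dimension, from which the flow starts again. The theorem holds beyond these times. Before the first of them, block averages of arbitrary functions of the spin evolve by the heat equation coupled to the flow (Theorem \ref{teo.obs}).

For $s=\frac d2$ the relevant scales are $r\approx e^{\pi^2\beta\tau}$ if $d=1$ and $\log r\approx e^{\pi^2\beta\tau}$ if $d=2$. For $s<\frac d2$ the clock stops at the finite time $T=T(\infty)$, and the set of magnetizations of all translation invariant Gibbs states converges to the convex hull of $\M_\tau$ (Corollary \ref{cor.mag}). For instance, a biaxial nematic has a biaxial, a uniaxial and an isotropic regime in the limit, with explicit thresholds (Example \ref{ej.nem}).

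\medskip
\noindent\textbf{Related results.} The one-loop equation for the $O(N)$ chain goes back to Kosterlitz \cite{Kos}. For general targets, mean curvature appears as a beta function in \cite{Leigh}, and the flow is studied from this point of view in \cite{BS}. Mathematical versions of Friedan's computation are given in \cite{Nguyen,GW}, in the setting of formal power series.

The rigorous results that we know for \eqref{intro.E} do not identify a flow. The bound \eqref{intro.IR} counts all $N$ directions, and the estimates of Mermin--Wagner type in \cite{Mermin,BPK,MMR} give upper bounds on the correlations. For general targets, infrared bounds are used in \cite{BCC} to compare long-range models with mean field theory, in a regime where the total Gaussian variance is small. Similarly, the low temperature expansion of \cite{GO} for $d\ge3$ concerns magnetizations close to $1$. In our regime the target is deformed by an amount of order one, and may collapse.

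For local models with a round sphere as target there are nonperturbative results of a different kind. They include the hierarchical model \cite{GK} and, very recently, exponential decay \cite{OA1,DHY} and the asymptotics of the mass for $N=4$ \cite{OA2}. They neither contain nor follow from ours. The mean curvature flow of orbits is studied, as a problem in geometry, in \cite{Pacini,LT,AR}; we prove the few facts that we need.

\medskip
\noindent\textbf{The approach.} We take one idea from the work of Fern\'andez Bonder and Salort \cite{FBS} on the homogenization of fractional energies. It is that, near a critical exponent, the relevant quantity is spread over so many dyadic scales that any bounded number of them is negligible. One can then coarse-grain freely across a band of scales, and the limit depends on one parameter. In \cite{FBS} this quantity is the energy, and here it is the variance. For $d=1$ and $s\uparrow\frac12$ the scales beyond $r$ carry the fraction $r^{-(1-2s)}$ of $T$, which is the analogue of their parameter $\theta$. We obtain sharp lower bounds from Young's inequality and an integration by parts against a test function, a step which resembles the duality argument of \cite{FBS}. Applied to the Gibbs measure, this is a form of the classical Bogoliubov inequality \cite{Mermin}.

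As a function of the scale, the block spins around a uniformly chosen site form a martingale which ends on $\M$. Gaussian domination shows that its covariance per unit of clock time is at most the identity, \emph{conditionally on the coarser block spin} (Proposition \ref{prop.up}). Duality shows that this bound is attained in the directions tangent to the orbit of the block spin (Proposition \ref{prop.low}). The reason is that the cost of a twist at a given scale comes from bonds at almost the same clock time (Lemma \ref{lema.stiff}). These two estimates force the martingale to follow the flow. This last step is inspired by the stochastic representation of mean curvature flow of Soner and Touzi \cite{ST}, and uses the squared distance function as in Ambrosio and Soner \cite{AS}.

\medskip
\noindent\textbf{A general target.} The upper bound on the covariance needs no symmetry. It implies that if the spins avoid the interior of a smooth convex body, then the block spins avoid the interior of its evolution by mean curvature (Theorem \ref{teo.gen}). Without symmetry we do not prove the opposite bound; see Section \ref{sec.com}.

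\medskip
\noindent\textbf{Organization.} In Section \ref{sec.tools} we define the states, the clock and the flow. General targets are treated in Section \ref{sec.gen} and orbits in Section \ref{sec.joint}. Section \ref{sec.com} discusses what remains open.

\section{Setting and tools}\label{sec.tools}

\subsection{Couplings and states}
Let $d$ and $s$ be as in \eqref{intro.E}, let $\beta\ge4$, and put $J(z)=|z|^{-d-2s}$, $J(0)=0$. The a priori distribution of a spin is a probability measure $\nu$ supported in a fixed ball of $\R^N$. Constants $c,C$, and those implicit in $\asymp$, never depend on $\beta$, $s$, the scales or the state. They may depend on $N$, on the ball and on the geometric data of each statement. Matrices carry the Hilbert--Schmidt norm.

We write $dk$ for the normalized Lebesgue measure on $[-\pi,\pi]^d$, and $\hat f(k)=\sum_xf(x)e^{-ik\cdot x}$. For $f\colon\Z^d\to\R$ with finite support and $\sum f=0$, let
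$$
V(f)=\int\frac{|\hat f(k)|^2}{\beta E(k)}\,dk,\qquad E(k)=\sum_zJ(z)(1-\cos k\cdot z).
$$
A translation invariant Gibbs state $\av\cdot$ for $\beta\E$ and $\nu$ is called \emph{admissible} if, for all such $f$ and all unit vectors $e$,
\begin{equation}\label{GD}\tag{$GD$}
\Av{\exp\Big(\sum_xf(x)\,e\cdot S_x\Big)}\le e^{V(f)/2}.
\end{equation}
Expanding to second order, we get $\av{|\sum f(x)S_x|^2}\le NV(f)$.

We use the following form of Gaussian domination \cite{FSS,FILS}; see also \cite{Biskup}. On a torus of even side, with a periodized reflection positive coupling and any $\nu$, inequality \eqref{GD} holds with the integral in $V(f)$ replaced by the Riemann sum over the nonzero momenta. Our $J$ is reflection positive, because $|z|^{-\alpha}$ is a positive multiple of
$$
\int_0^\infty e^{-\lambda|z|}\lambda^{\alpha-1}d\lambda\quad(d=1),\qquad
\int_0^\infty\!\!\int_\R\frac{e^{-|z_1|\sqrt{\lambda^2+p^2}}\,e^{ipz_2}}{\sqrt{\lambda^2+p^2}}\,\lambda^{\alpha-1}dp\,d\lambda\quad(d=2,\ z_1\ne0).
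$$
The function $|\hat f|^2/E$ is bounded, and continuous for $k\neq0$. Hence every infinite volume limit of these torus measures is admissible.

\subsection{The clock}
For a cube $B\subset\Z^d$ let $\uu_B=|B|^{-1}\mathbf 1_B$ and $M_B=\sum_x\uu_B(x)S_x$. For $B=\{0,\dots,r-1\}^d$ we write $\uu_r$ and $M_r$, and we define
$$
T(r)=\int\frac{1-|\hat\uu_r(k)|^2}{\beta E(k)}\,dk .
$$
In $M_r$ and $T(r)$ the side $r$ is always \emph{dyadic}, that is, $r\in\{1,2,4,\dots\}$. For real $r\ge1$ let
$$
\sigma(r)=1+\int_1^ru^{1-2s}du,\qquad w(r)=\frac{r^{2-d}}{\beta\,\sigma(r)} .
$$
These are the orders of magnitude of the stiffness at scale $r$ and of the variance of one dyadic scale.

\begin{lema}\label{lema.symb}
Let $r,\lambda\ge1$, $k\ne0$ and $\ell=\max\{1,1/|k|\}$. Then
\begin{enumerate}
\item $\sigma(r)\le\sigma(\lambda r)\le C\lambda^{7/4}\sigma(r)$ and $c\lambda^{-7/4}w(r)\le w(\lambda r)\le Cw(r)\le C/\beta$;
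\item $\sum_{|z|\le r}|z|^2J(z)\asymp\sigma(r)\asymp\sum_zJ(z)\min\{r^2,|z|^2\}$, and $E(k)\asymp\sigma(\ell)/\ell^2$;
\item $(\beta E(k))^{-1}\asymp|k|^{-d}w(1/|k|)$ if $|k|\le1$, and $(\beta E(k))^{-1}\le C(r|k|)^{-1/4}r^dw(r)$ if $|k|\ge1/r$.
\end{enumerate}
\end{lema}

\begin{proof}
We have $\sigma(r)\ge cr^{2-2s}$ and $\sigma(\lambda r)-\sigma(r)\le(\lambda r)^{2-2s}\log\lambda$, with $2-2s\le\frac32$. If $d=2$ then $w$ is decreasing, and if $d=1$ then $\beta w(r)\asymp r^{2s-1}$. This gives (1).

The sums in (2) are estimated by comparison with integrals, and the upper bound on $E$ follows. For the lower bound, if $|k|\le1$ we keep the terms $|z|\le\ell$, where $1-\cos k\cdot z\ge c(k\cdot z)^2$, and use the symmetries of the lattice. If $|k|>1$ we keep the terms $|z|=1$.

Item (3) follows from (2). For its second part, note that $\sigma(r)/r^2\le C(r/\ell)^{-1/4}\sigma(\ell)/\ell^2$ by (1), and that $r/\ell\ge cr|k|$.
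\end{proof}

\begin{lema}[Green function]\label{lema.green}
Let $f$ be supported in a cube $B$ of side $r$, with $\sum f=0$, and define $g$ by $\hat g=\hat f/(\beta E)$. Then $\hat g\in L^1$ and
$$
\|g\|_{\ell^2(B)}\le Cr^dw(r)\|f\|_2,\qquad V(f)=\sum_xf(x)g(x)\le Cr^dw(r)\|f\|_2^2 .
$$
\end{lema}

\begin{proof}
By Lemma \ref{lema.symb}(3) and Plancherel's identity, the part of $g$ with frequencies $|k|\ge1/r$ has $\ell^2$ norm at most $Cr^dw(r)\|f\|_2$. For $|k|<1/r$ we use $|\hat f(k)|\le Cr|k|\,r^{d/2}\|f\|_2$. The corresponding part of $g$ is bounded pointwise by
$$
Cr^{d/2}\|f\|_2\int_{\{|k|<1/r\}}r|k|^{1-d}\,w(1/|k|)\,dk\le Cr^{d/2}w(r)\|f\|_2 .
$$
The estimate for $V(f)$ follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lema}[Increments of the clock]\label{lema.clock}
Let $\rho\le r$ be dyadic, and divide a cube $B$ of side $r$ into cubes $b$ of side $\rho$. Then, in every admissible state,
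\begin{equation}\label{incr}
\avg_bV(\uu_b-\uu_B)=T(r)-T(\rho),\qquad\avg_b\av{|M_b-M_B|^2}\le N\big(T(r)-T(\rho)\big).
\end{equation}
Moreover $T(2r)-T(r)\asymp w(r)$, and
\begin{equation}\label{slow}
T(r)-T(\rho)\le\frac C\beta\log\frac{\sigma(r)}{\sigma(\rho)} .
\end{equation}
\end{lema}

\begin{proof}
Since $\avg_b\uu_b=\uu_B$, we have $\avg_b|\hat\uu_b-\hat\uu_B|^2=|\hat\uu_\rho|^2-|\hat\uu_r|^2$. This gives \eqref{incr}, and then Lemma \ref{lema.green} gives $T(2r)-T(r)\le Cw(r)$. The reverse inequality follows from Lemma \ref{lema.symb}(3), because
$$
|\hat\uu_r|^2-|\hat\uu_{2r}|^2=|\hat\uu_r|^2\Big(1-\prod_i\cos^2\frac{rk_i}2\Big)\ge c\qquad\text{for }\frac1{2r}\le|k|\le\frac1r .
$$
Consequently $T(r)-T(\rho)\le C\int_\rho^rw(u)\frac{du}u$. Since $\sigma'(u)=u^{1-2s}\ge u^{1-d}$, we have $w(u)/u\le\sigma'(u)/(\beta\sigma(u))$, and \eqref{slow} follows.
\end{proof}

By \eqref{incr} and translation invariance, every $1$-Lipschitz function $\psi$ satisfies
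\begin{equation}\label{transfer}
\big|\av{\psi(M_r)^2}^{1/2}-\av{\psi(M_\rho)^2}^{1/2}\big|\le\big(N(T(r)-T(\rho))\big)^{1/2}.
\end{equation}
The next lemma is only needed to make the results explicit.

\begin{lema}\label{lema.asym}
Let $\kappa=d-2s$ and $Y(r)=\int_1^ru^{-\kappa-1}du$. As $\beta\to\infty$ and $\kappa\to0$, uniformly in $r$,
$$
T(r)=\frac{1+o(1)}{\pi^2\beta}\,Y(r)+o(1)\quad(d=1),\qquad T(r)=\frac{1+o(1)}{\pi^2\beta}\,\log\big(1+Y(r)\big)+o(1)\quad(d=2).
$$
\end{lema}

\begin{proof}
By Lemma \ref{lema.symb}(3), replacing $1-|\hat\uu_r|^2$ by $\mathbf 1_{\{|k|>1/r\}}$ changes $T(r)$ by at most $Cw(r)$. The momenta outside a fixed neighborhood of $0$ contribute $O(1/\beta)$. Now let $(k,\kappa)\to(0,0)$ and $\ell=1/|k|$.

If $d=1$, then $E(k)/|k|^{2s}$ is a Riemann sum which tends to $\int_\R(1-\cos u)u^{-2}du=\pi$, and the formula follows.

If $d=2$, expanding the cosine for $|z|\le\ell$ gives $E(k)=\frac\pi2|k|^2(\sigma(\ell)+O(\ell^\kappa))$. Here $\ell^\kappa\le1+\kappa\sigma(\ell)=o(\sigma(\ell))$. Finally, $\sigma(u)=u^\kappa(1+(1-\kappa)Y(u))$, so that
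$$
\int_1^r\frac{du}{u\,\sigma(u)}=\frac{\log(1+(1-\kappa)Y(r))}{1-\kappa}.\qedhere
$$
\end{proof}

\subsection{The flow of an orbit}
Let $G\subset O(N)$ be a compact group with Lie algebra $\mathfrak g$. The vector $\vec H$ is the trace of the second fundamental form.

\begin{lema}\label{lema.flow}
For every orbit $\M$ there are orbits $\M_t$, $t\ge0$, with $\M_0=\M$, and times $0=t^*_0<\dots<t^*_L<t^*_{L+1}=\infty$, with the following properties. On each interval $[t_i^*,t^*_{i+1})$ the $\M_t$ form a smooth family of embedded submanifolds with normal velocity $\frac12\vec H$. The dimension drops at each of $t_1^*,\dots,t_L^*$, and $\M_{t^*_L}$ is finite. The Hausdorff distance between $\M_t$ and $\M_{t'}$ is at most $C|t-t'|^{1/2}$.
\end{lema}

\begin{proof}
Let $\M=Gp$ and $D=\dim\M$. If $D=0$ the flow is constant, so assume $D>0$. Let $\mathfrak h=\{\xi\in\mathfrak g\colon\xi p=0\}$, and let $\xi_1,\dots,\xi_D$ span a complement of $\mathfrak h$. In the subspace $W=\{x\colon\mathfrak hx=0\}$ consider the open set $\mathcal O$ where $\xi_1x,\dots,\xi_Dx$ are independent. For $x\in\mathcal O$ the mean curvature of $Gx$ at $x$ is
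$$
\vec H(x)=\sum_{i,j}g^{ij}(\xi_i\xi_jx)^\perp,\qquad(g^{ij})=(\xi_ix\cdot\xi_jx)^{-1},
$$
where $\perp$ denotes the component normal to the orbit. This vector is fixed by the stabilizer of $x$, so $\vec H$ is a smooth map from $\mathcal O$ to $W$.

Solve $\dot p=\frac12\vec H(p)$ in $\mathcal O$, and put $\M_t=Gp(t)$. An element of $G$ which fixes some $p(t)$ normalizes $\mathfrak h$, and so it preserves $\mathcal O$ and $\vec H$. By uniqueness it fixes the whole trajectory. Hence the stabilizer is constant, and the $\M_t$ are a smooth family of embeddings of $G/G_p$.

Since $x\cdot\vec H(x)=-D$, we have $|p(t)|^2=|p(0)|^2-Dt$. Thus the maximal time $t_1^*$ is finite, and the accumulation points of $p(t)$ as $t\uparrow t_1^*$ lie in $W\setminus\mathcal O$. Their orbits have dimension less than $D$.

For fixed $y$, the function $|x-y|^2+Dt$ solves $\partial_t=\frac12\Delta_{\M_t}$ along the flow, so its minimum over $\M_t$ is nondecreasing. Taking $y\in\M_{t'}$ with $t<t'$, we get $\dist(y,\M_t)^2\le D(t'-t)$. By $G$-invariance, $\dist(y,\M_t)$ is the Hausdorff distance between the two orbits. Therefore $\M_t$ converges to a single orbit $\M_{t_1^*}$, of lower dimension, and we repeat the construction from it.
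\end{proof}

\section{The limit for a general target}\label{sec.gen}

In all the limit statements below we consider a sequence of parameters $(\beta,s,r)$ and of admissible states such that
\begin{equation}\label{tau}
\beta\to\infty,\qquad T(r)\to\tau\in[0,\infty).
\end{equation}
In this section $\nu$ may also vary along the sequence, within the fixed ball.

\begin{thm}\label{teo.gen}
Let $\Omega_t\subset\R^N$, $0\le t<t_*$, be a smooth family of compact convex bodies whose boundaries move with normal velocity $\frac12\vec H$. Assume that $\nu$ gives no mass to the interior of $\Omega_0$, and that \eqref{tau} holds with $\tau<t_*$. Then
$$
\av{\dist(M_r,\R^N\setminus\Omega_\tau)^2}\to0 .
$$
\end{thm}

\subsection{The upper bound on the covariance}
We group the dyadic scales into bands. Fix an integer $K\ge1$ and let $R=2^K$. The \emph{blocks of level $j$} are the cubes of the grid of mesh $R^j$. Put
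$$
T_j=T(R^j),\qquad\gamma_j=T_j-T_{j-1},\qquad w_j=w(R^j).
$$
By Lemmas \ref{lema.symb}(1) and \ref{lema.clock},
\begin{equation}\label{band}
cKw_j\le\gamma_j\le CK/\beta .
\end{equation}
For $x$ in a block $B$ of level $j$ we set $m_j(x)=M_B$. If $j\ge1$, and $b$ runs over the $R^d$ blocks of level $j-1$ in $B$, we also set
$$
Y_b=M_b-M_B,\qquad A_j(x)=\avg_bY_b\otimes Y_b,\qquad a_j(x)=\min\{A_j(x)/\gamma_j,\,I\},
$$
where the minimum is applied to the eigenvalues. Thus $0\le a_j\le I$. The joint law of $m_j(x)$, $A_j(x)$ and $a_j(x)$ does not depend on $x$, which we often omit. Constants depending on $K$ are denoted by $C_K$.

\begin{prop}\label{prop.up}
For every $\delta\in(0,1)$ there are $K$ and $\beta_0$ such that, for $\beta\ge\beta_0$, every admissible state and every $j\ge1$,
$$
\gamma_j\le\delta^2,\qquad\av{\|A_j-\gamma_ja_j\|}\le\delta\gamma_j,\qquad\avg_b\av{|Y_b|^3}\le\delta\gamma_j .
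$$
\end{prop}

\begin{proof}
\emph{Step 1: one direction.} Fix a unit vector $e$, and let $y=(R^{-d/2}\,e\cdot Y_b)_b$, so that $|y|^2=e\cdot A_je$. For $\theta\in\R^{R^d}$ we have $\theta\cdot y=\sum_xf_\theta(x)\,e\cdot S_x$, where
$$
f_\theta=R^{-d/2}\sum_b\theta_b(\uu_b-\uu_B),\qquad\|f_\theta\|_2^2\le|\theta|^2/|B| .
$$
Write $V(f_\theta)=\theta\cdot\Gamma\theta$ with $\Gamma$ symmetric. Then $0\le\Gamma\le Cw_jI$ by Lemma \ref{lema.green}, and $\tr\Gamma=\gamma_j$ by \eqref{incr}. We integrate \eqref{GD} over a Gaussian vector $\theta$ with covariance $\lambda I$. If $\lambda\Gamma\le\frac12I$, this gives
$$
\av{e^{\lambda|y|^2/2}}\le\det(I-\lambda\Gamma)^{-1/2}\le\exp\Big(\frac{\lambda\gamma_j}2+C\lambda^2w_j\gamma_j\Big).
$$
By \eqref{band} we may take $\lambda=c(w_j\gamma_j)^{-1/2}$ with $c$ small. Hence
$$
\av{(e\cdot A_je-\gamma_j)_+}\le C(w_j\gamma_j)^{1/2}\le CK^{-1/2}\gamma_j .
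$$

\emph{Step 2: all directions.} Let $\epsilon<\frac14$. The largest eigenvalue of $A_j$ is at most $(1-2\epsilon)^{-1}$ times the maximum of $e\cdot A_je$ over an $\epsilon$-net of the unit sphere. Therefore
$$
\av{\|A_j-\gamma_ja_j\|}\le\big(C\epsilon+C_\epsilon K^{-1/2}\big)\gamma_j .
$$
We choose first $\epsilon$ and then $K$ so that this is at most $\delta\gamma_j$.

\emph{Step 3: the third moment.} By Lemma \ref{lema.green}, $V(\uu_b-\uu_B)\le C_Kw_j$. Thus \eqref{GD} gives $\av{|Y_b|^3}\le C_Kw_j^{3/2}\le C_K\beta^{-1/2}\gamma_j$. It remains to take $\beta_0$ large, using \eqref{band} for the bound on $\gamma_j$.
\end{proof}

\subsection{A chain rule across the scales}
For a symmetric matrix $a$ and a function $\Phi(x,t)$ on $\R^N\times[t_0,t_1]$, let
$$
\Lc_a\Phi=\tfrac12\tr(a\nabla^2\Phi)-\partial_t\Phi .
$$

\begin{lema}\label{lema.ito}
Let $\Phi\in C^3$, and let $\delta$, $K$ and $\beta$ be as in Proposition \ref{prop.up}. Let $i<n$ with $T_i,T_n\in[t_0,t_1]$, and let $B$ be a block of level $n$. Then
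$$
\avg_{x\in B}\Phi(m_i(x),T_i)=\Phi(M_B,T_n)+\sum_{j=i+1}^n\gamma_j\avg_{x\in B}\Lc_{a_j(x)}\Phi(m_j(x),T_j)+\mathcal R,
$$
where $\av{|\mathcal R|}\le C_\Phi\,\delta\,(T_n-T_i)$ and $C_\Phi$ does not depend on $\delta$ or $K$.
\end{lema}

\begin{proof}
Let $B'$ be a block of level $j$ and $b\subset B'$ a block of level $j-1$. Taylor's formula at $(M_{B'},T_j)$ gives
$$
\Phi(M_b,T_{j-1})=\Phi+\nabla\Phi\cdot Y_b+\tfrac12Y_b\cdot\nabla^2\Phi\,Y_b-\gamma_j\partial_t\Phi+O\big(|Y_b|^3+\gamma_j|Y_b|+\gamma_j^2\big).
$$
When we average over $b$, the linear term vanishes and the quadratic one becomes $\frac12\tr(A_j\nabla^2\Phi)$. By Proposition \ref{prop.up} we can replace $A_j$ by $\gamma_ja_j$, with a total error of mean at most $C_\Phi\delta\gamma_j$. Here we used $\avg_b\av{|Y_b|}\le(\delta\gamma_j)^{1/3}\le\delta$. Now average over $B'\subset B$ and sum over $j$.
\end{proof}

\subsection{Proof of Theorem \ref{teo.gen}}

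\begin{proof}[Proof of Theorem \ref{teo.gen}]
Fix $t_1\in(\tau,t_*)$ and let $\psi(x,t)=\dist(x,\R^N\setminus\Omega_t)$. Choose $\rho>0$ such that $\psi$ is smooth on $\{x\in\Omega_t,\ \psi\le3\rho,\ t\le t_1\}$. Let $\Phi=\chi(\psi^4)$, where $\chi$ is smooth, nondecreasing, equal to the identity on $[0,\rho^4]$ and constant on $[16\rho^4,\infty)$. Then $\Phi\in C^3$ and $\Phi\ge c\psi^4$. We claim that
\begin{equation}\label{sub}
\Lc_a\Phi\ge-C\Phi\qquad\text{for }0\le a\le I .
\end{equation}
This is clear where $\psi=0$, and also where $\psi\ge\rho$, since there $\Phi\ge\rho^4$. If $0<\psi<\rho$, let $\lambda_i\ge0$ be the principal curvatures at the nearest boundary point. The eigenvalues of $\nabla^2\psi$ are $0$ and $-\lambda_i/(1-\psi\lambda_i)\le0$, and $\partial_t\psi=-\frac12\sum\lambda_i$. Hence
$$
\Lc_a\Phi\ge2\psi^3\Big(\tr\nabla^2\psi+\sum_i\lambda_i\Big)\ge-C\psi^4 .
$$

Fix a small $\delta$, take $K$ from Proposition \ref{prop.up}, and let $n$ be the last level with $R^n\le r$. By \eqref{band}, $T_n\to\tau$. The numbers $y_j=\av{\Phi(m_j,T_j)}$ satisfy $y_0=0$ and, by Lemma \ref{lema.ito} and \eqref{sub},
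$$
y_l\le C\delta+C\sum_{j=1}^l\gamma_jy_j\qquad\text{for }l\le n .
$$
Since $\gamma_j\le\delta^2$ and $\sum\gamma_j\le t_1$, the discrete Gronwall lemma gives $y_n\le C\delta$. By \eqref{transfer} and the continuity of $\psi$ in $t$, we obtain $\limsup\av{\psi(M_r,\tau)^2}\le C\delta^{1/2}$. Finally, let $\delta\to0$.
\end{proof}

\section{The joint limit}\label{sec.joint}

\subsection{Setting and statements}
From now on $\M$ is a fixed orbit of a compact group $G\subset O(N)$, $\nu$ is its invariant probability measure, and $\M_t$ is the flow of Lemma \ref{lema.flow}. The states are not assumed to be $G$-invariant.

\begin{thm}\label{teo.main}
Under \eqref{tau}, $\av{\dist(M_r,\M_\tau)^2}\to0$.
\end{thm}

Before the first singular time, the block spin also determines the distribution of the spins inside the block.

\begin{thm}[Observables]\label{teo.obs}
Assume \eqref{tau} with $\tau<t_1^*$, and let $F\in C(\M)$. Let $u$ solve $\partial_tu=\frac12\Delta_{\M_t}u$ with $u(\cdot,0)=F$, where $\partial_t$ is the derivative along the normal trajectories of the flow. If $u_\tau$ is any continuous extension of $u(\cdot,\tau)$ to $\R^N$, then
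$$
\Av{\Big|\sum_x\uu_r(x)F(S_x)-u_\tau(M_r)\Big|}\to0 .
$$
\end{thm}

If $s<\frac d2$, then $T(\infty)=\int(\beta E)^{-1}dk$ is finite. Let $\mathcal K_{\beta,s}\subset\R^N$ be the set of the values of $\av{S_0}$ in all translation invariant Gibbs states, admissible or not.

\begin{cor}\label{cor.mag}
If $\beta\to\infty$, $s<\frac d2$ and $T(\infty)\to\tau<\infty$, then $\mathcal K_{\beta,s}$ converges in the Hausdorff distance to the convex hull of $\M_\tau$.
\end{cor}

The proofs are given in Section \ref{sec.proofs}. They need one more estimate, a lower bound on the covariance. Fix a basis $(\xi_\alpha)$ of $\mathfrak g$, and let
$$
\Xi(x)=\sum_\alpha\xi_\alpha x\otimes\xi_\alpha x,\qquad Q=-\sum_\alpha\xi_\alpha^2\ge0 .
$$
The range of $\Xi(x)$ is the tangent space of $Gx$ at $x$, and $\tr\Xi(x)=x\cdot Qx$.

\begin{prop}\label{prop.low}
In Proposition \ref{prop.up}, $\beta_0$ can be chosen so that, for all $j\ge1$,
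$$
\av{\tr\big(\Xi(m_j)(I-a_j)\big)}\le C\delta ,
$$
with $C$ independent of $\delta$ and $K$.
\end{prop}

\subsection{The cost of a twist}
Given an admissible state, we put
$$
U(z)=\av{S_0\cdot QS_z},\qquad q(r)=\av{M_r\cdot QM_r},\qquad\tilde E(k)=\sum_zJ(z)U(z)(1-\cos k\cdot z).
$$
The function $U$ is even and bounded, so $|\tilde E|\le CE$. For dyadic $\rho\le r$ we have, in the notation of Lemma \ref{lema.clock},
\begin{equation}\label{qinc}
0\le q(\rho)-q(r)=\avg_b\av{(M_b-M_B)\cdot Q(M_b-M_B)}\le C\big(T(r)-T(\rho)\big).
\end{equation}

\begin{lema}[Effective stiffness]\label{lema.stiff}
For every dyadic $r$ and every $k\ne0$,
$$
\tilde E(k)\le\Big(q(r)+\frac C\beta\big(\log\beta+\log_+(r|k|)\big)\Big)E(k).
$$
\end{lema}

\begin{proof}
Let $\ell=\max\{1,1/|k|\}$. Let $\rho$ be the largest dyadic number with $\sigma(\beta\rho)\le\sigma(\ell)/\beta$, and let $\rho=1$ if there is none. In both cases $\sigma(2\beta\rho)>\sigma(\ell)/\beta$, so Lemma \ref{lema.symb}(1) gives
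\begin{equation}\label{rho}
\sigma(\ell)\le C\beta^3\sigma(\rho).
\end{equation}

\emph{Step 1: averaging at scale $\rho$.} Let $\omega(z)=J(z)(1-\cos k\cdot z)\ge0$, and let $\varphi$ be the law of the difference of two independent points with law $\uu_\rho$. The value $(U*\varphi)(z)$ has the form $\av{M_b\cdot QM_{b+z}}$ for a cube $b$ of side $\rho$. It is at most $q(\rho)$ by the Cauchy--Schwarz inequality. Therefore
$$
\tilde E(k)\le q(\rho)E(k)+C\|\omega-\omega*\varphi\|_1 .
$$
We claim that the last norm is at most $CE(k)/\beta$. It vanishes if $\rho=1$. Otherwise, let $\Lambda=\beta\rho$, so that $\Lambda\le\ell=1/|k|$ and $\sigma(\Lambda)\le\sigma(\ell)/\beta$. Every $h$ in the support of $\varphi$ satisfies $|h|\le2\rho\le\Lambda/2$. By Lemma \ref{lema.symb},
$$
\sum_{|z|\le\Lambda}|\omega(z+h)-\omega(z)|\le C|k|^2\sigma(\Lambda)\le CE(k)/\beta .
$$
For $|z|>\Lambda$, the mean value theorem gives
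$$
|\omega(z+h)-\omega(z)|\le C|h|\Big(\frac1{|z|}+|k|\Big)J(z)\min\{1,|k|^2|z|^2\}\le\frac C\beta J(z)\min\{1,|k|^2|z|^2\}.
$$
The sum of these terms is also at most $CE(k)/\beta$, which proves the claim.

\emph{Step 2: from $\rho$ to $r$.} If $\rho\ge r$, then $q(\rho)\le q(r)$. If $\rho<r$, then \eqref{qinc}, \eqref{slow} and \eqref{rho} give
$$
q(\rho)-q(r)\le\frac C\beta\Big(\log\beta+\log_+\frac{\sigma(r)}{\sigma(\ell)}\Big)\le\frac C\beta\big(\log\beta+\log_+(r|k|)\big).\qedhere
$$
\end{proof}

\begin{lema}\label{lema.flat}
If $B$ is a cube of dyadic side $r$ and $x\in B$, then $|\av{M_B\cdot QS_x}-q(r)|\le C\beta^{-1/4}$.
\end{lema}

\begin{proof}
The function $x\mapsto\av{M_B\cdot QS_x}=\avg_{y\in B}U(x-y)$ is Lipschitz with constant $C/r$. Let $b\subset B$ be a cube of side $\rho=\lceil\beta^{-1/4}r\rceil$ containing $x$. Replacing $S_x$ by $M_b$ changes the expectation by at most $C(\rho-1)/r\le C\beta^{-1/4}$. Moreover, by Lemma \ref{lema.green}, $\av{|M_b-M_B|^2}\le C(r/\rho)^dw(r)\le C\beta^{-1/2}$.
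\end{proof}

\subsection{The lower bound by duality}

\begin{proof}[Proof of Proposition \ref{prop.low}]
Let $B$ be a block of level $j$, with side $r=R^j$, and let $b\subset B$ be a block of level $j-1$. Put $f=\uu_b-\uu_B$, $Y=Y_b$ and $q=q(r)$. Note that $r^d\|f\|_2^2\le R^d$. We will show that
\begin{equation}\label{low}
\av{Y\cdot\Xi(M_B)Y}\ge q\,V(f)-C_K\beta^{-1/4}w_j .
\end{equation}
The left-hand side equals $\sum_\alpha\av{F_\alpha^2}$, where $F_\alpha=(\xi_\alpha M_B)\cdot Y$.

\emph{Step 1: integration by parts.} Let $g\colon\Z^d\to\R$ have finite support. Let $X_\alpha$ be the derivative at $t=0$ along the twist $S_x\mapsto e^{tg(x)\xi_\alpha}S_x$. The twist preserves the product of the measures $\nu$. Hence the Gibbs property gives $\av{X_\alpha F}=\beta\av{F\,X_\alpha\E}$, both for $F=F_\alpha$ and for $F=X_\alpha\E$. The series defining the derivatives of $\E$ converge uniformly. Since $|S_x|$ is constant and $\xi_\alpha$ is antisymmetric,
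$$
X_\alpha^2\E=\sum_{\{x,y\}}J(x-y)\big(g(x)-g(y)\big)^2\,\xi_\alpha S_x\cdot\xi_\alpha S_y,\qquad\sum_\alpha\av{X_\alpha^2\E}=\int|\hat g|^2\tilde E\,dk .
$$
Also, with $M^g=\sum_x\uu_B(x)g(x)S_x$,
$$
\sum_\alpha X_\alpha F_\alpha=\sum_xf(x)g(x)\,M_B\cdot QS_x-Y\cdot QM^g .
$$

\emph{Step 2: Young's inequality.} We apply $F^2\ge2F\phi-\phi^2$ with $F=F_\alpha$ and $\phi=\beta X_\alpha\E$. By Step 1,
\begin{equation}\label{young}
\sum_\alpha\av{F_\alpha^2}\ge2\sum_xf(x)g(x)\av{M_B\cdot QS_x}-2\av{Y\cdot QM^g}-\beta\int|\hat g|^2\tilde E\,dk .
\end{equation}
The right-hand side is continuous with respect to $\hat g\in L^1(dk)\cap L^2(E\,dk)$. Trigonometric polynomials are dense in this space, because $E$ is bounded. So \eqref{young} holds for the function $g$ of Lemma \ref{lema.green}, given by $\hat g=\hat f/(\beta E)$.

\emph{Step 3: the three terms.} For this $g$ we have $\sum fg=V(f)$, and Lemma \ref{lema.green} gives $\sum|fg|\le C_Kw_j$ and $|M^g|\le C_Kw_j$. By Lemma \ref{lema.flat}, the first term in \eqref{young} is at least $2qV(f)-C_K\beta^{-1/4}w_j$. Since $\av{|Y|}\le C_K\beta^{-1/2}$, the second one has modulus at most $C_K\beta^{-1/2}w_j$. For the third one we use Lemmas \ref{lema.stiff}, \ref{lema.green} and \ref{lema.symb}(3):
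$$
\beta\int|\hat g|^2\tilde E\,dk\le qV(f)+\frac C\beta\int\big(\log\beta+\log_+(r|k|)\big)\frac{|\hat f|^2}{\beta E}\,dk\le qV(f)+C_K\frac{\log\beta}\beta\,w_j .
$$
This proves \eqref{low}.

\emph{Step 4: conclusion.} Averaging \eqref{low} over $b$, and using \eqref{incr} and \eqref{band}, we get
$$
\av{\tr(\Xi(m_j)A_j)}\ge\gamma_j\av{\tr\Xi(m_j)}-C_K\beta^{-1/4}\gamma_j .
$$
By Proposition \ref{prop.up}, replacing $A_j$ by $\gamma_ja_j$ changes the left-hand side by at most $C\delta\gamma_j$. Divide by $\gamma_j$ and take $\beta_0$ such that $C_K\beta_0^{-1/4}\le\delta$.
\end{proof}

\subsection{Proofs of Theorems \ref{teo.main} and \ref{teo.obs} and Corollary \ref{cor.mag}}\label{sec.proofs}

\begin{proof}[Proof of Theorem \ref{teo.main}]
Call $\tau$ \emph{good} if the conclusion holds for all sequences satisfying \eqref{tau} with this limit. By \eqref{transfer} with $\rho=1$, the time $0$ is good.

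\emph{Step 1: the test function.} Let $[t_0,t_1]$ be contained in one of the intervals $[t_i^*,t^*_{i+1})$, and let $\psi(x,t)=\dist(x,\M_t)$. Choose $\rho>0$ such that the nearest point projection $\pi_t$ onto $\M_t$ is smooth on $\{\psi\le3\rho\}$. There, let $P=P(x,t)$ be the orthogonal projection onto the tangent space of $\M_t$ at $\pi_t(x)$.

Let $\Phi=\frac12\chi(\psi^2)$, where $\chi$ is smooth, nondecreasing, equal to the identity on $[0,\rho^2]$ and constant on $[4\rho^2,\infty)$. Then $\Phi$ is smooth, and $\Phi\asymp\psi^2$ on the ball containing the spins. We claim that on this ball, for $0\le a\le I$,
\begin{equation}\label{geo}
\Lc_a\Phi\ge\tfrac12\mathbf 1_{\{\psi<\rho\}}\|a-P\|^2-C\Phi-C\tr\big(\Xi(x)(I-a)\big).
\end{equation}
This is clear where $\psi\ge\rho$. If $\psi<\rho$, let $y=\pi_t(x)$ and $v=x-y$. Let $W_v$ be the shape operator of $\M_t$ at $y$ in the direction $v$, extended by zero on the normal space, so that $\tr W_v=v\cdot\vec H$. Then $\nabla\Phi=v$ and $\nabla\pi_t=(I-W_v)^{-1}P$, whence
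$$
\nabla^2\Phi=(I-P)-W_v+O(|v|^2),\qquad\partial_t\Phi=-\tfrac12v\cdot\vec H .
$$
It follows that
$$
\Lc_a\Phi=\tfrac12\tr\big((I-P)a\big)+\tfrac12\tr\big(W_v(I-a)\big)+O(|v|^2).
$$
The second term is at least $-C\tr(P(I-a))$. For the first one, $a^2\le a$ implies
$$
\|a-P\|^2\le\tr\big((I-P)a\big)+\tr\big(P(I-a)\big).
$$
The matrix $\Xi(y)$ has the same range as $P$, and its rank is constant on the compact set $\bigcup_t\M_t$, $t\in[t_0,t_1]$. Therefore $P\le C\,\Xi(y)\le C\,\Xi(x)+C|v|^2I$, and \eqref{geo} follows.

\emph{Step 2: between singular times.} Assume that $t_0$ is good, and let $\tau\in(t_0,t_1)$. Fix a small $\delta$ and take $K$ from Proposition \ref{prop.up}. Let $i$ be the first level with $T_i\ge t_0$, and $n$ the last one with $R^n\le r$. By \eqref{band}, $T_i\to t_0$ and $T_n\to\tau$. Put
$$
y_j=\av{\Phi(m_j,T_j)},\qquad z_j=\av{\mathbf 1_{\{\psi(m_j,T_j)<\rho\}}\|a_j-P(m_j,T_j)\|^2}.
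$$
By Lemma \ref{lema.ito}, \eqref{geo} and Proposition \ref{prop.low}, for $i<l\le n$,
$$
y_l+\frac12\sum_{j=i+1}^l\gamma_jz_j\le y_i+C\delta+C\sum_{j=i+1}^l\gamma_jy_j .
$$
The discrete Gronwall lemma gives
\begin{equation}\label{gron}
\max_{i\le j\le n}y_j+\sum_{j=i+1}^n\gamma_jz_j\le C(y_i+\delta).
\end{equation}
Since $t_0$ is good, $y_i\to0$. By \eqref{transfer} and the continuity of the flow, $\limsup\av{\psi(M_r,\tau)^2}\le C\delta$. As $\delta$ is arbitrary, $\tau$ is good.

\emph{Step 3: singular times.} Let $\tau>0$, and assume that every $t<\tau$ is good. The dyadic increments of the clock are at most $C/\beta$. So, given $t<\tau$, there are dyadic $r'\le r$ with $T(r')\to t$. By \eqref{transfer} and Lemma \ref{lema.flow},
$$
\limsup\av{\dist(M_r,\M_\tau)^2}^{1/2}\le C(\tau-t)^{1/2}.
$$
Hence $\tau$ is good. The theorem follows by alternating Steps 2 and 3 finitely many times.
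\end{proof}

\begin{proof}[Proof of Theorem \ref{teo.obs}]
By the maximum principle we may assume that $F$ is smooth. By Theorem \ref{teo.main}, the choice of the extension $u_\tau$ does not matter. We keep the notation of the previous proof, with $t_0=0$, $i=0$, $y_0=0$ and $\tau<t_1<t_1^*$.

Let $\Psi$ be a smooth function with $\Psi(x,t)=u(\pi_t(x),t)$ on $\{\psi\le\rho\}$. On $\M_t$ its gradient is tangential, so there $\tr(P\nabla^2\Psi)=\Delta_{\M_t}u$ and $\partial_t\Psi=\partial_tu$. Thus $\Lc_P\Psi=0$ on $\M_t$, and for $0\le a\le I$,
$$
|\Lc_a\Psi|\le C\psi+C\,\mathbf 1_{\{\psi<\rho\}}\|a-P\| .
$$
Let $B$ be a block of level $n$. Lemma \ref{lema.ito}, the Cauchy--Schwarz inequality and \eqref{gron} give
$$
\Av{\Big|\avg_{x\in B}F(S_x)-\Psi(M_B,T_n)\Big|}\le C\delta+C\sum_{j=1}^n\gamma_j\,(y_j+z_j)^{1/2}\le C\delta^{1/2}.
$$
Now average over the blocks $B$ contained in the cube of side $r$. By \eqref{incr} and \eqref{band}, replacing $\Psi(M_B,T_n)$ by $\Psi(M_r,\tau)$ produces an error which tends to zero. Finally, let $\delta\to0$.
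\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.mag}]
We use three standard facts \cite[Chapters 14--16]{Georgii}. The set $\mathcal K=\mathcal K_{\beta,s}$ is compact and convex. In a translation invariant Gibbs state, $M_r$ converges in $L^2$ to the magnetization $M_\infty\in\mathcal K$ of the ergodic component. Finally, $\max_{m\in\mathcal K}e\cdot m$ is the right derivative at $h=0$ of the pressure with a priori measure $e^{h\,e\cdot x}\nu(dx)$.

Choose $r$ with $T(\infty)-T(r)\le1/\beta$. By Theorem \ref{teo.main} and \eqref{transfer},
\begin{equation}\label{inf}
\av{\dist(M_\infty,\M_\tau)^2}\to0
\end{equation}
for every choice of admissible states, and hence uniformly in that choice. In particular, $\mathcal K$ contains a point at distance $o(1)$ from $\M_\tau$. Since $\mathcal K$ is convex and $G$-invariant, the convex hull of $\M_\tau$ lies within distance $o(1)$ of $\mathcal K$.

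For the other inclusion, fix a unit vector $e$. Take a limit of torus measures with field $he$, at a point $h>0$ where the pressure is differentiable, and then let $h\downarrow0$ along such points. Inequality \eqref{GD} does not depend on the a priori measure, so we obtain an admissible state. By convexity of the pressure, this state maximizes $e\cdot\av{S_0}$. Therefore \eqref{inf} gives, uniformly in $e$,
$$
\max_{m\in\mathcal K}e\cdot m=\av{e\cdot M_\infty}\le\max_{x\in\M_\tau}e\cdot x+o(1).\qedhere
$$
\end{proof}

\subsection{Examples}
In the infinite volume limit with $s\uparrow\frac d2$, Lemma \ref{lema.asym} gives
\begin{equation}\label{tauex}
\tau=\lim\frac1{\pi^2\beta(1-2s)}\quad(d=1),\qquad\tau=\lim\frac1{\pi^2\beta}\log\frac1{1-s}\quad(d=2).
\end{equation}

\begin{exam}[Spheres]
If $\M$ is the unit sphere of $\R^N$, $N\ge2$, then $\M_t$ is the sphere of squared radius $(1-(N-1)t)_+$. Hence $m_*^2\to(1-(N-1)\tau)_+$, to be compared with \eqref{intro.IR}. If $F$ is a spherical harmonic of degree $l$ and $(N-1)\tau<1$, Theorem \ref{teo.obs} shows that its block average is asymptotically
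$$
\big(1-(N-1)\tau\big)^{\frac{l(l+N-2)}{2(N-1)}}\,F\big(M_r/|M_r|\big).
$$
\end{exam}

\begin{exam}[Nematics]\label{ej.nem}
Let $\M$ be the set of real symmetric $n\times n$ matrices with a given spectrum, on which $SO(n)$ acts by conjugation. At a diagonal matrix with entries $\mu_i$, the rotations in the coordinate planes give mutually orthogonal tangent vectors. The formula for $\vec H$ in the proof of Lemma \ref{lema.flow} yields
$$
\dot\mu_i=-\frac12\sum_{j\colon\mu_j\ne\mu_i}\frac1{\mu_i-\mu_j} .
$$
Thus the eigenvalues of the block spin attract each other, and stay together after they collide.

Take $n=3$ and a traceless matrix $p$ with distinct eigenvalues, which describes a biaxial molecule. Until the first collision the characteristic polynomial solves $\partial_t=\frac14\partial_x^2$. So the determinant is constant, while the squared norm decreases at rate $3$. The discriminant vanishes when the squared norm reaches $\varrho=(54(\det p)^2)^{1/3}$. After that the orbit is a projective plane, whose squared norm decreases at rate $2$. With $\tau$ as in \eqref{tauex}, the limit magnetization is therefore
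$$
\text{biaxial for }\tau<\tau_1=\frac{\|p\|^2-\varrho}3,\qquad\text{uniaxial for }\tau_1\le\tau<\tau_1+\frac\varrho2,\qquad\text{zero afterwards.}
$$
The uniaxial regime is absent exactly when $\det p=0$.
\end{exam}

\section{Further comments}\label{sec.com}

\begin{itemize}
\item \emph{Targets without symmetry.} The group is needed for Proposition \ref{prop.low}, where it ensures that a constant twist costs no energy. For a generic target we expect the fluctuations to generate a potential on $\M$ which pins the spins, so that Theorem \ref{teo.main} should fail for the volume measure. Whether a suitable choice of $\nu$, depending on $\beta$, restores it is left open.
\item \emph{The local model.} For the nearest-neighbor coupling in the plane $\sigma$ is constant and \eqref{slow} is false. The cost of a twist then comes from the shortest bonds, and Lemma \ref{lema.stiff} is not available. Our argument does not give the Ricci flow.
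\item \emph{Exact transitions.} All our statements are limits as $\beta\to\infty$. In particular, after a singular time we show that the magnetization is close to an orbit of lower dimension, and not that it lies exactly on one at a fixed temperature.
\end{itemize}

\end{document}
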